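# Charge, Statistics, and Drift of Laughlin Quasiholes without a Screening Hypothesis

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

The fractional charge and statistics of Laughlin quasiholes are usually derived by assuming that a classical plasma screens. Here we prove that it does at $\nu=1/3$ on the sphere, starting from the recently established spectral gap of the parent Hamiltonian. A quasihole carries an exponentially localized charge $e/3$. The exchange phase of two quasiholes is $\pi/3$, up to corrections exponentially small in their separation, uniformly in the number of electrons. We then derive the drift of a quasihole from the many-electron dynamics, and find that the leading quantum correction of the point-particle picture is absent. We also show that suitable potentials braid quasiholes in real time with exponentially small error. Finally we obtain the rotation induced by probes at general positions, which contains a term $\hbar/3$ for each separated pair.

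## 1. Introduction

The quasiparticles of a Hall fluid are expected to move as particles of fractional charge and statistics. Levien, Nayak and Wilczek [1] proposed to read these properties from drifts in weak fields, from motion along guided paths, and from the rotation that a charged probe imparts to the fluid. Their drift formulas treat the quasiparticle as a point whose charge and flux are given in advance, and their rotation formula is for a central probe. The charge and flux themselves come from an argument that assumes screening in a classical plasma. To our knowledge this assumption has not been proved at any fractional filling in two extended dimensions.

In this paper we prove it at $\nu=1/3$, with exponential accuracy, and derive drift, guidance and rotation from the Hamiltonian of the electrons. The values $e/3$ and $\pi/3$ are the expected ones; the proof and the error bounds are new. We treat quasiholes of the short-range model on the sphere. Quasielectrons, edges, Coulomb interactions and compressible states are not considered.

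## 2. Quasiholes and the Screening Problem

Consider $N$ electrons in the lowest Landau level of a sphere [2] of radius $\sqrt N/2$. The flux is $Q=m(N-1)+n$, with $m\ge3$ odd and $n\ge1$, and we set $\hbar=1$. The magnetic length, given by $\ell^2=N/2Q$, is then of order one. A point is a unit spinor $x=(u,v)$. We write
$$[xy]=\sqrt N\,(u_xv_y-v_xu_y),$$
and measure distances by the chord $|xy|=|[xy]|$. The measure $dx$ is area divided by $\pi$, and has total mass $N$. Orbitals are forms (homogeneous polynomials in $u,v$) of degree $Q$.

Let $H$ be the sum over pairs of the projectors on relative angular momenta $1,3,\dots,m-2$, and let $P$ project on its kernel in Fock space. The $N$-electron zero modes are
$$\Phi_S=S(X)\,\Delta^m,\qquad X(x)=\prod_i[z_ix],\qquad \Delta=\prod_{i<j}[z_iz_j],\tag{2.1}$$
where $S$ is any homogeneous polynomial of degree $n$ in the coefficients of the form $X$. Indeed a zero mode is divisible by $\Delta^m$, and the quotient is symmetric and of degree $n$ in each spinor.

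Laughlin's state [3] with quasiholes at $w=(w_1,\dots,w_n)$ is $\Psi_w=\prod_aX(w_a)\,\Delta^m$. We put $Z(w)=\|\Psi_w\|^2$ and $|w\rangle=\Psi_w/\sqrt Z$, and take all expectation values in this state. Let $\psi(x)$ annihilate the normalized coherent orbital at $x$. The density operator is $\hat\rho(x)=\kappa\,\psi^\dagger(x)\psi(x)$, with $\kappa=(Q+1)/N$, and $\rho(x)=\langle\hat\rho(x)\rangle$.

$Z$ is the partition function of a plasma at inverse temperature $2m$ containing $n$ guest charges. If the plasma screens, fractional charge and statistics follow [3,4]. Lambert, Lundholm and Rougerie [5] proved the necessary estimates for $m=1$ and left the fractional case open. The estimates of [6] hold at all temperatures but, as their authors note, are not precise enough for this purpose. Exponential decay of correlations is known in the plane for $m\le1$ [7], and on thin cylinders [8]. Chern classes [9] constrain integrals of the Berry curvature rather than the phase of a given path.

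Our one substantial input is the gap inequality
$$H^2\ge\gamma H\quad\text{on the whole Fock space, for all sufficiently large }Q.\tag{2.2}$$
For $m=3$ this is Theorem 1.1 of [10], with $\gamma=1/25$; see also [11]. **Our results are therefore unconditional for $m=3$.** For larger $m$ they are conditional on (2.2).

The closest earlier use of (2.2) is [12]. There the gap is shown to survive the pinning of zeros at one pole. A sum of local observables in any zero mode is also shown to differ from its Laughlin value by at most a constant times the electron deficit. That is a bound rather than a determination of charge or statistics, and we do not use it.

Throughout, $N$ is large, and $C,c$ are positive constants that depend only on $m,n,\gamma$ and may change from line to line. Let $d(x)$ be the distance from $x$ to the nearest quasihole, and let $D$ be 2 plus the largest distance between quasiholes. Put
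$$\epsilon(r)=C\,D^Ce^{-cr}.\tag{2.3}$$
Fixed powers of $r$ and $D$ can be absorbed in $\epsilon$, and $\int_{d\ge r}\epsilon(d(x))\,dx$ is again of the form $\epsilon(r)$. For $1\le r\le\sqrt N$, call $w_b$ *$r$-isolated* if no other quasihole is closer to it than $r$.

We now record the main results. For arbitrary positions, coincident ones included,
$$|\rho(x)-\rho_0|\le\epsilon(d(x)),\qquad \rho_0=1+\frac{n}{mN}.\tag{2.4}$$
If a disc contains $k$ quasiholes and $d\ge r$ on its boundary, then
$$\int_{\rm disc}(\rho-\rho_0)\,dx=-\frac km+O(\epsilon(r)).\tag{2.5}$$
If $w_b$ is $r$-isolated, and $\nabla_b$ is the gradient in $w_b$, then
$$\nabla_b\log Z=-\frac1m\sum_{a\ne b}\nabla_b\log|w_aw_b|^2+O(\epsilon(r)).\tag{2.6}$$
Consequently a closed path of the unordered configuration, on which all quasiholes stay $r$-isolated, has Berry phase
$$\Theta=-2\pi\Big(1+\frac{n-1}{mN}\Big)\mathcal A+\frac1m\sum_{a<b}\int d\arg(\zeta_a-\zeta_b)+O(\epsilon(r)\times\text{length}).\tag{2.7}$$
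Here $\zeta=v/u$, $\mathcal A$ is the total signed area enclosed in the measure $dx$, and $D$ is maximized along the path. The first term tends to the Aharonov–Bohm phase of a charge $e/m$. The second gives $\pi/m$ for an exchange. For two quasiholes at distance $r$ one has $D=r+2$, so the error in (2.6) is simply $Ce^{-cr}$, however large $N$ may be.

## 3. Pinning: How Zeros Determine the State

When the $w_a$ are distinct, $\Psi_w$ is the only zero mode annihilated by every $\psi(w_a)$. We need a stable version of this fact, with constants independent of $N$. This is the main new step, and it makes no use of the gap.

Two elementary remarks will be used repeatedly. First, take the local coordinate $\sqrt N\,v/u$ centered at any point. On a disc of fixed radius, the modulus of a form of degree $O(N)$ is that of a holomorphic function, times a smooth factor bounded above and below. Thus the mean value inequality, the maximum principle and Cauchy's estimates hold on the unit scale with uniform constants. Second, since $\|\psi\|=1$,
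$$\frac{N!}{(N-t)!}\int|\Phi(y_1,\dots,y_t,z')|^2dz'=\kappa^t\|\psi(y_t)\cdots\psi(y_1)\Phi\|^2\le\kappa^t\|\psi(y_1)\Phi\|^2.\tag{3.1}$$
In particular no state has density above $\kappa$.

Let $Z_0=\|X(y)^n\Delta^m\|^2$. By rotation invariance this does not depend on $y$, so Hölder's inequality gives $Z(w)\le Z_0$. Write $\lambda_y(x)=1+|xy|$. We claim that there is an exponent $p$ such that, for every point $y$, every $S$, and every form $G$ of degree $N-1$,
$$\big|S([y\,\cdot\,]G)\big|\,\sqrt{Z_0}\ \le\ C\Big(\sup_x\lambda_y^p|G|\Big)^n\,\|\psi(y)\Phi_S\|.\tag{3.2}$$
The idea is to interpolate $G$ at the electron positions of a typical configuration.

*Typical configurations.* Abbreviate $\lambda=\lambda_y$ and $X_i=X/[z_i\,\cdot\,]$. Draw $z$ from the probability density $|X(y)|^{2n}|\Delta|^{2m}/Z_0$, and consider
$$\int\lambda^{-3}\Big|\frac{X(x)}{X(y)}\Big|^{2n}dx,\qquad\sum_i\lambda(z_i)^{-3},\qquad\sum_i\lambda(z_i)^{-2n-2m-3}\Big|\frac{X(y)}{X_i(z_i)}\Big|^{2m}.\tag{3.3}$$
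All three have bounded mean. For the first, $|X(x)/X(y)|^{2n}$ has mean exactly one, by rotation invariance. For the second, the density is at most $\kappa$. For the third, let $\Delta'$ be the product $\Delta$ without electron 1. The mean is
$$\int\lambda(z_1)^{-2n-2m-3}|z_1y|^{2n+2m}dz_1\ \times\ \frac N{Z_0}\int|X_1(y)|^{2n+2m}|\Delta'|^{2m}dz'.$$
The first factor is bounded. In the second, bound $|X_1(y)|^{2m}$ by $C$ times the average of $|X_1(z_1)|^{2m}$ on the circle $|z_1y|=1$. The result is $C$ times the average density on that circle, which is at most $C\kappa$.

By Markov's inequality, the three quantities (3.3) are at most $C$ on a set $\mathcal G$ of probability at least $1/2$. On $\mathcal G$,
$$|X(x)|\le C\lambda(x)^2|X(y)|,\qquad|X_i(z_i)|\ge c\lambda(z_i)^{-C}|X(y)|,\qquad|X(x)|\ge\tfrac12|X(y)|\ \text{ for }|xy|\le c_0.\tag{3.4}$$
The first bound comes from the mean value inequality and the second from the last sum in (3.3). The third follows from the first by Cauchy's estimate, for a small constant $c_0$.

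*Moving a few electrons.* Fix disjoint sets $\Gamma_2,\dots,\Gamma_n$, of $n+1$ points each, in the region $0<|xy|\le c_0$, at $N$-independent values of the local coordinate. For a set $T$ of $t\le n$ electrons, let $z^{T,\mathbf y}$ be the configuration obtained by moving them to $y_1=y$ and $y_j\in\Gamma_j$, $2\le j\le t$. Put $\lambda_T=\prod_{i\in T}\lambda(z_i)$ and $X^T=\prod_{i\notin T}[z_i\,\cdot\,]$. On $\mathcal G$,
$$\frac{|\Delta(z)|}{|\Delta(z^{T,\mathbf y})|}=\frac{|\Delta(z_T)|\prod_{i\in T}|X^T(z_i)|}{|\Delta(\mathbf y)|\prod_j|X^T(y_j)|}\le C\lambda_T^C.\tag{3.5}$$
To see this, note that $|\Delta(z_T)|\le\lambda_T^t$ and $|\Delta(\mathbf y)|\ge c$, while $|X^T(y_j)|\ge c|X(y)|/\lambda_T$ by (3.4). Also $|X^T(z_i)|\le C\lambda(z_i)^2|X(y)|$. This last bound is the maximum principle on a circle about $z_i$, of radius between 1 and 2, chosen to stay a distance $c$ from the $t$ points $z_T$.

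*Interpolation.* Lagrange's formula reads $G=\sum_iG(z_i)X_i/X_i(z_i)$. If $\tilde S$ is the symmetric $n$-linear form of $S$, then
$$S([y\,\cdot\,]G)=\sum_{i_1,\dots,i_n}\ \prod_a\frac{G(z_{i_a})}{X_{i_a}(z_{i_a})}\ \tilde S\big([y\,\cdot\,]X_{i_1},\dots,[y\,\cdot\,]X_{i_n}\big).$$
Let $T$ be the set of distinct indices in a term. Each $X_{i_a}$ is $X^T$ times a form of degree $t-1$, whose coefficients in the local coordinate are at most $C\lambda_T$.

Now $Y\mapsto S([y\,\cdot\,]X^TY)$ is a homogeneous polynomial on the $t$-dimensional space of such forms. At $Y=\prod_{j\ge2}[y_j\,\cdot\,]$ it has degree at most $n$ in each $y_j$. It is therefore determined, with bounded constants, by its values for $y_j\in\Gamma_j$. These are the values of $S(X)$ in the configurations $z^{T,\mathbf y}$.

Combine this with (3.4) and (3.5), and put $g=\sup\lambda^p|G|$. On $\mathcal G$ we obtain
$$|S([y\,\cdot\,]G)|\,|X(y)|^n|\Delta(z)|^m\le Cg^n\sum_{T,\mathbf y}\lambda_T^{\,C-p}\,|\Phi_S(z^{T,\mathbf y})|,$$
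where the exponent $C$ does not depend on $p$. Choose $p=C+3$. Square, apply Cauchy–Schwarz using $\sum_T\lambda_T^{-3}\le C$, and integrate over $\mathcal G$. The left side is at least $\frac12|S([y\,\cdot\,]G)|^2Z_0$. On the right, the integral of $\lambda_T^{-3}$ over $z_T$ is bounded. There are $\binom Nt$ sets of size $t$, so (3.1) bounds what remains by $Cg^{2n}\|\psi(y)\Phi_S\|^2$. This proves (3.2).

From now on, let all points under discussion lie within $R\ge2$ of a pole $o=(1,0)$. A first consequence of (3.2) is that
$$Z(w)\ \ge\ \|\psi(y)\Psi_w\|^2\ \ge\ cR^{-C}Z_0\qquad\text{if }d(y)\ge1.\tag{3.6}$$
To prove it, take $S(F)=\prod_aF(w_a)$ and $G(x)=\sum_ae^{i\phi_a}(w_a^\dagger x)^{N-1}$, for which $g\le CR^p$. By Jensen's formula, $\log|G(w_b)|$ has nonnegative average over the phases. Some choice of phases therefore gives $\prod_b|G(w_b)|\ge1$, and (3.2) gives (3.6). A point with $d(y)\ge1$ always exists within distance $C$ of $o$.

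We also need upper bounds. Expand $X=\sum_kb_ke_k$, with $e_k=\binom Nk^{1/2}u^{N-k}v^k$. Let $L_o$ be the total angular momentum, counted from zero for the orbital at $o$. On the $N$-electron zero modes put
$$\Lambda=\tfrac m2N(N-1)+nN-L_o.$$
The state $b_{k_1}\cdots b_{k_n}\Delta^m$ has $\Lambda=|k|=\sum_a k_a$.

The beta integral gives $\int|xo|^{2j}|e_k|^2dx\le(k+1)\cdots(k+j)$, and hence $\sup\lambda_o^j|e_k|\le C_j(1+k)^{j/2}$. Apply Minkowski's inequality in $L^{2n}(|\Delta|^{2m}dz)$ to $b_k=\frac{N+1}N\int e_k^*X\,dx$, and then Hölder's inequality. This gives
$$\|b_{k_1}\cdots b_{k_n}\Delta^m\|\le C(1+|k|)^{3n/2}\sqrt{Z_0}.\tag{3.7}$$
As a function of $k$, $|e_k(w_a)|^2$ is a binomial distribution with mean at most $R^2$. Thus (3.6) and (3.7) give, for each $s$,
$$\|(1+\Lambda)^s|w\rangle\|\le C_sR^{C_s}.\tag{3.8}$$
By Cauchy's estimates the same bound holds for the first two derivatives of $|w\rangle$ in the local coordinates of the $w_a$.

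We can now state the pinning inequality. Let $\perp$ denote the component orthogonal to $|w\rangle$. There is a fixed integer $s$ such that, if the $w_a$ are at least $\delta\in(0,1]$ apart, every $N$-electron zero mode satisfies
$$\|\Phi_\perp\|^2\le C(R/\delta)^C\,\|(1+\Lambda)^s\Phi\|\,\sum_a\|\psi(w_a)\Phi\|.\tag{3.9}$$

For the proof write $\Phi=\Phi_S$, $\sigma=\sum_a\|\psi(w_a)\Phi\|$, and $\|F\|_*=\sup\lambda_o^p|F|$. A form $F$ of degree $N$ that vanishes at $w_a$ can be divided by $[w_a\,\cdot\,]$. The maximum principle and (3.2) then give $|S(F)|\sqrt{Z_0}\le CR^C\|F\|_*^n\,\sigma$. The forms
$$Y_a(x)=(w_a^\dagger x)^{N-n+1}\prod_{b\ne a}\frac{[w_bx]}{[w_bw_a]}$$
satisfy $Y_a(w_b)=\delta_{ab}$ and $\|Y_a\|_*\le C(R/\delta)^C$. Since $S$ has degree $n$, its $n$-th mixed difference is
$$\sum_{B\subseteq\{1,\dots,n\}}(-1)^{|B|}S\Big(F-\sum_{a\in B}F(w_a)Y_a\Big)=\beta\prod_aF(w_a),\qquad\beta=n!\,\tilde S(Y_1,\dots,Y_n).$$
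In every term with $B$ nonempty, the argument vanishes at some $w_a$. Hence for all $F$,
$$\Big|S(F)-\beta\prod_aF(w_a)\Big|\sqrt{Z_0}\le C(R/\delta)^C\|F\|_*^n\,\sigma.$$
Polarize this at $e_{k_1},\dots,e_{k_n}$ and use (3.7). For $s$ large enough the sum over the $k_a$ converges, and
$$\|(1+\Lambda)^{-s}(\Phi-\beta\Psi_w)\|\le C(R/\delta)^C\sigma.$$
Finally $\|\Phi_\perp\|^2=\langle\Phi_\perp,\Phi-\beta\Psi_w\rangle$, and (3.8) gives $\|(1+\Lambda)^s\Phi_\perp\|\le CR^C\|(1+\Lambda)^s\Phi\|$. This proves (3.9).

## 4. Locality and Local Rotations

The loss in (3.9) is only a power. The gap supplies an exponential to set against it, through the standard combination of a Lieb–Robinson bound [13] with a Gaussian filter [14]. We give the short argument in our setting.

By Schur's lemma, the projector on relative angular momentum $j$ is a bounded multiple of the integral over $x$ of the projector on the pair state centered at $x$. That state involves only the first $j+1$ orbitals about $x$. Each of these is a bounded multiple of a Fourier component of the coherent orbitals on the unit circle about $x$. Thus $H$ is a superposition, with bounded density, of quartic monomials in $\psi,\psi^\dagger$ whose arguments lie within distance 2 of one another.

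Since $|\{\psi(x),\psi^\dagger(y)\}|\le e^{-|xy|^2/2}$, the commutator $[H,\psi(x)]$ is a superposition of cubic monomials, with a weight Gaussian in their distance from $x$. Let $M(t)$ be the supremum over $x$ of $e^{|xy|}\|\{\psi_t^\#(x),\psi^\#(y)\}\|$. Here the subscript denotes Heisenberg evolution, and each $\psi^\#$ may be $\psi$ or $\psi^\dagger$. The equation of motion and the Leibniz rule give $M(t)\le C+v_0\int_0^{|t|}M$ for a constant $v_0$, so $M(t)\le Ce^{v_0|t|}$.

Let $A$ and $B$ be monomials of degree at most four, a distance $h\ge1$ apart, with $A$ even. Then $\|[A_t,B]\|\le Ce^{v_0|t|-h}$. Put
$$\tilde A=\frac1{\sqrt{2\pi h}}\int e^{-t^2/2h}A_t\,dt,\qquad\bar A=PAP.$$
Splitting the integral at $|t|=h/2v_0$ gives $\|[\tilde A,B]\|\le Ce^{-ch}$. Moreover $\tilde AP=e^{-hH^2/2}AP$, so by (2.2) both $\tilde AP$ and $P\tilde A$ equal $\bar A$ up to $Ce^{-\gamma^2h/2}$. Therefore
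$$\|[\bar A,\bar B]\|\le Ce^{-ch}.\tag{4.1}$$

Removing an electron from a zero mode leaves a zero mode, so $\bar\psi=\psi P$. Because $\psi(w_a)|w\rangle=0$, it follows that $\psi(w_a)\bar\rho(x)|w\rangle=O(e^{-c|xw_a|})$.

Take $o=w_1$. The operator $\Lambda$ commutes with $P$, and the $j$-fold commutator of $L_o$ with $\hat\rho(x)$ has norm at most $C_j\lambda_o(x)^{2j}$. Hence $\bar\rho(x)|w\rangle$ obeys a bound of the form (3.8), with $R=D+d(x)$. Applying (3.9) gives
$$\big\|\big(\bar\rho(x)-\rho(x)\big)|w\rangle\big\|\le\epsilon(d(x)).\tag{4.2}$$
Nearly coincident quasiholes cause no difficulty. Shift them by $O(\delta)$ so that they are $\delta$ apart, with $\delta=e^{-c'd(x)}$. By (3.8) this changes the left side by at most $CR^C\delta$, while (3.9) loses only $\delta^{-C}$. Then take $c'$ small.

Next we show that rotations can be applied locally. Truncated symmetry generators play a related role in the index theory of gapped lattice systems [15]. The beta integral gives
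$$L_o+\hat N=\frac{Q+2}N\int|xo|^2\hat\rho(x)\,dx,\tag{4.3}$$
where $\hat N$ is the number operator. So if $f$ is an affine function on $\mathbb R^3$, restricted to the sphere, then $J=\int f\hat\rho\,dx$ generates a rigid rotation. Its velocity field is the $E\times B$ drift
$$\xi=\frac Q{Q+2}\,\ell^2\,\hat{\mathbf n}\times\nabla f,$$
where $\hat{\mathbf n}$ is the unit normal with the appropriate orientation.

Consider either of two cases:

- $y=w_b$ is $r$-isolated.
- $y$ is any point and $r=d(y)$. In this case terms containing $\nabla_b$ are to be omitted below.

Normalize $|f|\le\lambda_y^2$. Let $J_\Omega=\int_\Omega f\hat\rho\,dx$, where $\Omega$ is the disc of radius $r/2$ about $y$. Then
$$\big(-i\bar J_\Omega|w\rangle-\xi\cdot\nabla_b|w\rangle\big)_\perp=O(\epsilon(r)).\tag{4.4}$$

To prove this, apply each $\psi(w_a)$ to the vector in parentheses. For $a\ne b$ the derivative term is annihilated, and the other term is small by (4.1). For $a=b$, (4.1) lets us replace $\bar J_\Omega$ by the full $J$. But $-iJ|w\rangle$ equals $\sum_a\xi\cdot\nabla_a|w\rangle$ plus a multiple of $|w\rangle$, and what is left after the subtraction is annihilated by $\psi(w_b)$. Now use (3.9) as before, shifting only quasiholes other than $w_b$.

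It follows that, for Hermitian number-conserving $A$,
$$\xi\cdot\nabla_b\langle A\rangle=i\langle[\bar J_\Omega,\bar A]\rangle+O(\epsilon(r)\|A\|).\tag{4.5}$$
If $A$ is a monomial located within $r/4$ of $y$, then (4.1) lets us replace the commutator by $[J,A]$. Let $\rho_2(x,z)=\kappa\langle\psi^\dagger(x)\hat\rho(z)\psi(x)\rangle$ be the pair density. We obtain three facts.

(a) $|\nabla\rho(x)|\le\epsilon(d(x))$. This is the second case, with $y=x$.

(b) Within $r/4$ of $y$, both $\rho(z)$ and $\rho_2(y,z)$ are invariant under rotations about $y$, up to $\epsilon(r)$. Here we take $f\propto|xy|^2$, for which $\xi(y)=0$.

(c) Moving an $r$-isolated quasihole carries the density within $r/4$ of it along rigidly and leaves the density elsewhere unchanged, up to $\epsilon(r)$ per unit length.

For the last part of (c), there are two possibilities for a point $x$ with $|xw_b|>r/4$. If $d(x)\ge r/8$, then (4.2) and (3.8) give $|\nabla_b\rho(x)|\le\epsilon(d(x))$. Otherwise $x$ is near another quasihole and at least $3r/8$ from $\Omega$, so (4.5) and (4.1) apply.

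## 5. Screening: Charge and Statistics

In the theory of Coulomb fluids, screening is deduced from assumed clustering by means of the force balance equation [16]. We can now supply the clustering. By (4.1), $\rho_2(x,z)=\langle\bar\rho(x)\bar\rho(z)\rangle+O(e^{-c|xz|})$. Using (4.2) at both points gives
$$|\rho_2(x,z)-\rho(x)\rho(z)|\le Ce^{-c|xz|}+\epsilon(d(x))\,\epsilon(d(z)).\tag{5.1}$$

Define the mean field of the plasma by
$$\mathcal E(x)=\sum_a\nabla\log|xw_a|^2+m\int\rho(z)\,\nabla_x\log|xz|^2dz.$$
Differentiating $|\Psi_w|^2$ in one electron coordinate gives the exact identity
$$\rho(x)\,\mathcal E(x)=\nabla\rho(x)-m\int\big[\rho_2(x,z)-\rho(x)\rho(z)\big]\nabla_x\log|xz|^2dz.\tag{5.2}$$

Let $d=d(x)\ge1$. The first term on the right is $O(\epsilon(d))$ by (a). The part of the integral with $|xz|<d/4$ is $O(\epsilon(d))$ by (b), since the kernel is odd under a half turn about $x$. The remaining part is $O(\epsilon(d))$ by (5.1). Finally, (3.6) and $Z\le Z_0$ give $\rho(x)\ge c(D+d)^{-C}$. Therefore
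$$|\mathcal E(x)|\le\epsilon(d(x)).\tag{5.3}$$

Since $\nabla_x^2\log|xz|^2=4(\delta_z-1/N)$ in the measure $dx$, Gauss's law reads
$$\nabla\cdot\mathcal E=4\Big[\sum_a\delta_{w_a}+m(\rho-\rho_0)\Big].$$
Integrating over a disc and using (5.3) proves (2.5). Integrating over the unit disc about $x$ and using (a) proves (2.4); for bounded $d(x)$ there is nothing to prove.

To obtain (2.6), hold $\rho$ fixed and put
$$\varphi(x)=\sum_{a\ne b}\log|xw_a|^2+m\int\rho(z)\log|xz|^2dz.$$
Differentiating $Z$ under the integral sign shows that
$$\nabla\varphi(w_b)=\sum_{a\ne b}\nabla_b\log|w_aw_b|^2+m\,\nabla_b\log Z.$$
We must show that this is small.

Let $\chi$ be the difference between $\varphi$ and its image under a half turn about $w_b$. In the disc of radius $r/4$ about $w_b$, $\nabla^2\chi=O(\epsilon(r))$ by (b). On the boundary, $\nabla\varphi=\mathcal E-\nabla\log|xw_b|^2$, so $\nabla\chi=O(\epsilon(r))$ by (5.3). As $\chi$ is odd, $\chi$ itself is $O(\epsilon(r))$ there. The maximum principle and the interior gradient estimate for Poisson's equation now give $2\nabla\varphi(w_b)=\nabla\chi(w_b)=O(\epsilon(r))$. This is (2.6).

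For the Berry phase, replace each spinor $w_a$ by $(1,\zeta_a)$. The state becomes holomorphic and symmetric in the $\zeta_a$, with squared norm $\mathcal Z=Z\prod_a(1+|\zeta_a|^2)^N$. Equation (2.6) then says that, up to the stated error,
$$\frac{\partial\log\mathcal Z}{\partial\zeta_b}=\Big(N+\frac{n-1}m\Big)\frac{\zeta_b^*}{1+|\zeta_b|^2}-\frac1m\sum_{a\ne b}\frac1{\zeta_b-\zeta_a}.\tag{5.4}$$
For a holomorphic family, $\Theta=i\oint\langle w|d|w\rangle=-\,{\rm Im}\oint\sum_b(\partial_{\zeta_b}\log\mathcal Z)\,d\zeta_b$. Substituting (5.4) gives (2.7).

## 6. Rotation, Quantum Drift, and Guidance

In [1], a central probe that binds $n$ quasiholes adds angular momentum $nN$. That umbrella formula can now be extended to general positions. Let $k\ge0$ quasiholes sit at $o$, and let the others be $r$-isolated, at polar angles $\theta_a$. Enlarge $D$ so that all lie within $D$ of $o$. On the holomorphic states $\Lambda$ acts as $\sum_a\zeta_a\partial_{\zeta_a}$, so $\langle\Lambda\rangle=\sum_a\zeta_a\partial_{\zeta_a}\log\mathcal Z$. From (5.4), the excess of $\langle L_o\rangle$ over the Laughlin value $\frac m2N(N-1)$ is
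$$\delta L=nN-\Big(N+\frac{n-1}m\Big)\sum_a\sin^2\frac{\theta_a}2+\frac1m\left[\binom n2-\binom k2\right]+O(\epsilon(r)).\tag{6.1}$$
For $k=n$ this is Eq. (4.7) of [1]. The last explicit term contributes $1/m$ for each separated pair. A connection between angular momentum and statistics was proposed in [17]; here it is a theorem with an error bound.

Call $\delta\rho=\rho-\rho_0$, within $r/4$ of an $r$-isolated quasihole, its *cloud*. By (b) and (2.5), the cloud is circular and has weight $-1/m$, up to $\epsilon(r)$.

Suppose that all the quasiholes are $r$-isolated. Any two can be interchanged along a path of length $O(D)$ on which all stay $cr$-isolated. The state is unchanged, so by (c) and (2.4) the clouds agree up to $\epsilon(r)$. Let $\mu=\int|xw_a|^2\delta\rho\,dx$. Take $o=w_1$ and $D\le\sqrt N/2$, so that $\cos\theta_a\ge1/2$. Averaging (4.3) over circles about each quasihole gives
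$$\langle L_o\rangle+N=\frac{Q+2}N\Big[\frac{\rho_0N^2}2+\sum_a\Big(\mu\cos\theta_a-\frac{|w_ao|^2}m\Big)\Big]+O(\epsilon(r)).$$
Comparison with (6.1) leaves $\big(\frac{Q+2}N\mu-\frac{m-3}{2m}\big)\sum_a\cos\theta_a=O(\epsilon(r))$. Thus
$$-m\mu=\frac Q{Q+2}\,(3-m)\,\ell^2+O(\epsilon(r)).\tag{6.2}$$
This is the second-moment sum rule, previously obtained by assuming screening [18].

Now add a weak potential, $H+\eta\hat V$ with $\hat V=\int V\hat\rho\,dx$, and measure time in units of $1/\eta$. As $\eta\to0$, zero modes evolve under $\bar V=P\hat VP$. One integration by parts in Duhamel's formula, using (2.2), bounds the error of this standard approximation by
$$\frac{C\eta}\gamma\Big[\sup_t\|\hat V\|+\int\big(\|\hat V\|^2+\|\partial_t\hat V\|\big)dt\Big].$$
This bound is uniform in $N$ for potentials confined to a bounded region. For extended potentials we take $\eta\to0$ first. What follows concerns the evolution under $\bar V$, with $|V|\le1$.

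Consider first the *drift* of an $r$-isolated quasihole in a smooth potential. Its center of charge is $\mathbf R=-m\int_\Omega\mathbf x_\parallel(\hat\rho-\rho_0)\,dx$, where $\parallel$ denotes projection on the tangent plane at $w_b$. Each component is a constant plus $-mJ_\Omega$, with $f$ a Cartesian coordinate. In the state $|w\rangle$,
$$\frac d{dt}\langle J_\Omega\rangle=-i\langle[\bar J_\Omega,\bar V]\rangle=-\int\delta\rho\ \xi\cdot\nabla V\,dx+O(\epsilon(r)).$$
Here we have applied (4.5) and (c) to $\hat\rho(x)$ where $d(x)<r$, used (4.2) elsewhere, and integrated by parts. Hence
$$\frac{d\langle\mathbf R\rangle}{dt}=\frac Q{Q+2}\,\ell^2\int(-m\,\delta\rho)\,(\hat{\mathbf n}\times\nabla V)_\parallel\,dx+O(\epsilon(r)).\tag{6.3}$$
The velocity is the $E\times B$ drift averaged over the cloud. Form-factor descriptions of this kind are used in recent work on anyon bands, for example [19], with screening as an assumption.

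Let all the quasiholes be $r$-isolated and let $N\to\infty$. Inserting (6.2) gives
$$\frac{d\langle\mathbf R\rangle}{dt}=\ell^2\,\hat{\mathbf n}\times\nabla\Big[V+\frac{3-m}4\,\ell^2\nabla^2V\Big]+\cdots.\tag{6.4}$$
Apart from $O(\epsilon(r))$, the remainder is bounded by a constant times the fourth absolute moment of the cloud times the supremum of the fifth derivatives of $V$. For a single quasihole, (2.4) bounds that moment uniformly in $N$.

Two comparisons with [1] follow. First, a point particle with magnetic length $\sqrt m\,\ell$, in a minimal wave packet, would have the coefficient $m/2$ in place of $(3-m)/4$. The two agree only at $m=1$. At $\nu=1/3$ the true coefficient vanishes, so this leading quantum drift cannot be used to measure the charge of a localized quasihole.

Second, (6.3) contains no drift due to the flux attached to distant quasiholes. Statistics enters instead through the size of an orbit of given angular momentum. With $k$ quasiholes pinned at $o$ and one mobile at $w$, (6.1) gives, as $N\to\infty$,
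$$|wo|^2=2m\ell^2\Big(\langle\Lambda\rangle+\frac km\Big)+O(\epsilon(r)).$$

Finally consider *guidance*. Choose paths $w_a(t)$ on which all the quasiholes stay $r$-isolated, and let $D$ be maximized along them. Within $r/2$ of $w_a(t)$, let $V(x,t)$ be an affine function whose drift velocity at $w_a$ is $\dot w_a$. In the planar limit this is a uniform electric field, possibly with a harmonic trap added. Elsewhere $V$ is arbitrary.

Use (4.4) in each disc and (4.2) outside. The components of $-i\bar V|w\rangle$ and $\frac d{dt}|w\rangle$ orthogonal to $|w\rangle$ then agree up to $\epsilon(r)$. By Duhamel's formula, the state that starts as $|w(0)\rangle$ becomes
$$\Phi(t)=\exp\Big(i\Theta-i\int_0^t\langle\hat V\rangle\,dt'\Big)\,|w(t)\rangle+O(t\,\epsilon(r)),\tag{6.5}$$
where $\Theta=i\int\langle w|d|w\rangle$ is given by (2.7) for a closed path.

Within the zero-mode space no further adiabatic limit is needed, and the quasiholes neither spread nor deform. By (2.4), $\langle\hat V\rangle$ is a background term plus a sum of one-quasihole terms, up to $\epsilon(r)$. The only phase in (6.5) that depends on how the paths wind around one another is therefore the statistical one.

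Thus at $\nu=1/3$ the charge and statistics of quasiholes, and their appearance in drift, guidance and rotation, follow from the parent Hamiltonian with exponentially small errors.
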